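\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{con}[thm]{Conjecture}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\tM}{\widetilde{\mathcal M}^0_k}
\newcommand{\rd}{\mathrm d}
\newcommand{\bh}{\mathbf h}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\dom}{dom}

\title{Monopoles and the Sen Conjecture beyond $L^2$}
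\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the dimension of the space of harmonic forms of any given polynomial growth on the strongly centred moduli space of $\mathrm{SU}(2)$ monopoles, in every degree, for every magnetic charge $k$ and every electric charge $\ell$. The answer is the one for $\gcd(k,\ell)$ identical free particles. It follows that Sen's conjecture holds in $L^p$ for all $1\le p<\infty$, and that it fails for $p=\infty$ exactly when $k$ and $\ell$ have a common factor. No compactification of the moduli space is assumed.
\end{abstract}

\maketitle

\section{Introduction}

Let $\cN_k$ be the moduli space of framed $\mathrm{SU}(2)$ monopoles of charge $k$ on $\RR^3$. It is a complete hyperK\"ahler manifold of dimension $4k$, on which translations and the circle $\TT$ of changes of framing act isometrically \cite{AH}. Put $\cM_k=\cN_k/\RR^3$ and $\cM_k^0=\cM_k/\TT$. The universal cover $\tM$ of $\cM^0_k$ is the \emph{strongly centred} space. Its deck group is $\ZZ_k$, and there are isometries
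\[
\cN_k=\RR^3\times\cM_k,\qquad \cM_k=(\TT\times\tM)/\ZZ_k .
\]
A complex form on $\tM$ has \emph{electric charge} $\ell$ if each $k$-th root of unity acts on it by its $\ell$-th power. Let $\cH^i_{k,\ell}$ be the space of $L^2$ harmonic $i$-forms of electric charge $\ell$.

\begin{con}[Sen \cite{Sen}]\label{sen}
The space $\cH^i_{k,\ell}$ is one-dimensional if $\gcd(k,\ell)=1$ and $i=2k-2$, and is zero otherwise.
\end{con}

Segal and Selby \cite{SS} computed the ordinary cohomology of $\tM$ and deduced that the predicted forms exist. Hitchin \cite{Hi} proved the vanishing outside the middle degree, and the case $k=2$; see also \cite{HHM}. Fritzsch, Kottke and Singer \cite{FKS} derived the coprime case from a compactification whose construction they deferred to a sequel. Assuming that compactification, Kottke and Rochon \cite{KR} proved the case $k=3$.

The conjecture records only part of what S-duality suggests. If $q=\gcd(k,\ell)$, the charge $(k,\ell)$ should be carried at zero energy by $q$ identical bound states, with no forces between them. For $q>1$ these states are not square-integrable, so the conjecture does not see them. We shall determine all of those which have polynomial growth.

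Let $\rho$ be $1$ plus the distance from a base point of $\tM$. Let $\cH^i_{k,\ell}(\mu)$ be the space of $i$-forms $u$ of electric charge $\ell$ with
\[
\Delta u=0,\qquad |u|=O(\rho^\mu).
\]
Let $V=\{t\in\RR^q:\sum t_j=0\}$, with its action of the symmetric group $\Sigma_q$. Put $E=\RR^3\otimes V$, and let $\cP_\mu$ be the space of complex harmonic polynomials on $E$ of degree at most $\mu$.

\begin{thm}\label{main}
Let $k\ge1$, $\ell\in\ZZ$ and $q=\gcd(k,\ell)$. For every $i$ and every real $\mu\ge0$,
\begin{equation}\label{formula}
\dim\cH^i_{k,\ell}(\mu)=\dim\Big(\cP_\mu\otimes\Lambda^{i-2(k-q)}(\RR^4\otimes V)\Big)^{\Sigma_q}.
\end{equation}
If $q=1$, these forms decay exponentially. If $q>1$, no non-zero harmonic form of electric charge $\ell$ tends to zero at infinity.
\end{thm}

Thus, up to a shift of degree, the sector $(k,\ell)$ has as many harmonic forms of each growth as the sector $(q,0)$. For example, the bounded harmonic forms on the Atiyah--Hitchin manifold $\cM^0_2$ have dimensions $1,0,6,0,1$ in degrees $0,\dots,4$.

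\begin{cor}\label{Lp}
Conjecture~\ref{sen} holds with $L^p$ in place of $L^2$ for every $1\le p<\infty$, and the space of $L^p$ harmonic forms is independent of $p$ in this range. For $p=\infty$ it holds in the sector $(k,\ell)$ if and only if $\gcd(k,\ell)=1$.
\end{cor}

The case $p=2$ is obtained as one step of an induction. The rest of the theorem needs a quantitative description of the Laplacian at low energy.

\subsection{Clusters and the Flat Model}

The geometric input is Theorem~\ref{chart}. It says that where a monopole splits into clusters at distance at least $R$ from each other, the metric is a product up to $O(R^{-1/2})$. Much finer asymptotics are known for clusters of bounded size, through the work of Gibbons--Manton \cite{GM}, Bielawski \cite{B1,B2,B3} and Kottke--Singer \cite{KS}. We need only the leading term, but we need it for clusters as large as a fixed fraction of $R$, and we need the gluing map to be one-to-one and onto. The construction is in the tradition of Taubes' gluing \cite{JT}.

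As in \cite{SS,FKS}, the relative phases of the clusters give a spectral gap unless every cluster has charge divisible by $k/q$. This confines low-energy forms to a neighbourhood of a copy of $E/\Sigma_q$. We show that on a large scale $R$ the operator $\rd+\rd^*$ agrees with a constant-coefficient operator on $E$, up to an error $O(R^{-\gamma})$.

The dimension count then follows the three-circles method which Ding \cite{Di}, Xu \cite{Xu} and Huang \cite{Hu} developed for harmonic functions. We also use a three-annulus argument in the style of Simon \cite{Si}, and an iteration over scales in the style of Avellaneda--Lin \cite{AL}. The rate $R^{-\gamma}$ is what allows us to reach integer values of $\mu$.

The plan is as follows. In \S\ref{prelim} we collect estimates for monopoles, and in \S\ref{clusters} we construct the cluster charts. The coprime case is treated in \S\ref{coprime}. In \S\ref{flat} we establish the flat model, and in \S\ref{proof} we prove Theorem~\ref{main}. Constants $C,c>0$ and exponents $\gamma>0$ depend only on $k$ unless we say otherwise, and may change from line to line. Unmarked norms are $L^2$ norms.

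\section{Geometric Preliminaries}\label{prelim}

\subsection{Monopoles and their Positions}

Identify $\mathfrak{su}(2)$ with $\RR^3$ under the cross product. We regard a connection and a Higgs field $\Phi$ on $\RR^3$ as a single connection $A$ on $\RR\times\RR^3$, invariant in the first coordinate $x_0$. Thus $\nabla_0=[\Phi,\cdot]$, the Bogomolny equation is $F^+=0$, and $|\Phi|\to1$ at infinity. Integrals are over $\RR^3$. The Sobolev spaces $H^j$ are defined using $\nabla$, and by Kato's inequality the Sobolev constants do not depend on $A$. An estimate \emph{in $H^\infty$} is one that holds in each $H^j$, with a constant depending on $j$.

We use the following standard facts \cite{JT,T1,AH}. A solution which differs from a framed monopole by a form in $H^1$ is again a framed monopole. The tangent space of $\cN_k$ is the $L^2$ kernel of
\[
\cD_A=(\rd_A^*,\sqrt2\,\rd_A^+).
\]
The tangent vectors $\iota_\mu F$, $0\le\mu\le3$, are parallel and orthogonal, and they generate $\TT\times\RR^3$. We scale the $L^2$ metric $g$ so that they have squared length $k$.

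Give $\Sym^k(\RR^3)$ the quotient metric from $(\RR^3)^k$. The \emph{a priori} estimates of Taubes \cite[Appendix~C]{T2} and the compactness theorem \cite[Proposition~3.8]{AH}, both reviewed in \cite{FKS}, attach to each monopole $m$ a \emph{position} $\pi(m)\in\Sym^k(\RR^3)$ with the following properties. If $\delta=1+\dist(\cdot,\pi(m))$ on $\RR^3$, then
\begin{equation}\label{taubes}
1-|\Phi|\le C\delta^{-1},\quad |F|\le C\delta^{-2},\quad |\nabla^jF|\le C_j,\quad |\nabla^j[\Phi,F]|\le C_je^{-c\delta}.
\end{equation}
If the boundary of a bounded domain is at distance at least $C$ from $\pi(m)$, the degree of $\Phi$ on it is the number of points of $\pi(m)$ inside. Finally, monopoles with bounded position form a relatively compact set.

Counting points by degrees shows that two monopoles whose Higgs fields differ everywhere by at most $1/4$ have positions a bounded distance apart.

Fix a smooth equivariant map $\psi:\RR^3\to\RR^3$ with $\psi(v)=v/|v|$ for $|v|\ge1/4$. By \eqref{taubes}, $\nabla\psi(\Phi)$ and all its derivatives are $O(e^{-c\delta})$.

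\begin{lem}\label{modes}
A unit tangent vector $a\in\ker\cD_A$ satisfies $|\nabla^ja|\le C_j\delta^{-2}$ and $|\nabla^j[\Phi,a]|\le C_je^{-c\delta}$.
\end{lem}

\begin{proof}
The Weitzenb\"ock formula expresses $\nabla^*\nabla a$ as a commutator of $F$ with $a$. So $a$ and its derivatives are uniformly bounded and tend to zero at infinity. Where $\delta$ is large, the part $a^\perp$ orthogonal to $\Phi$ satisfies
\[
(\Delta+\tfrac12)|a^\perp|\le Ce^{-c\delta},
\]
with $\Delta$ the non-negative Laplacian. The maximum principle gives $|a^\perp|\le Ce^{-c\delta}$, and interpolation gives the derivatives.

The real form $\bar a=\langle a,\psi(\Phi)\rangle$ lies in $L^2$. Let $\cD_0$ be the untwisted operator, which is the Dirac operator of $\RR^3$. Then $\cD_0\bar a$ is bilinear in $a$ and $\nabla\psi(\Phi)$, so it is $O(e^{-c\delta})$ with all its derivatives. The kernel of $\cD_0^{-1}$ is $O(|x|^{-2})$, and the result follows.
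\end{proof}

In particular $\dist(\pi(m),\pi(m'))\le C(1+\dist(m,m'))$. Now $\Sym^k(\RR^3)$ is bi-Lipschitz to a Lipschitz retract of a euclidean space, by a theorem of Almgren \cite[Theorem~2.1]{DS}. We may therefore restrict $\pi$ to a net in the space of centred monopoles modulo $\TT$, and extend it again. After this bounded change, $\pi$ is Lipschitz, $\TT$-invariant and equivariant under translations. A further bounded change makes its barycentre smooth.

Let $X\subset\Sym^k(\RR^3)$ be the cone of divisors with barycentre $0$. Recentring gives a proper Lipschitz map $\pi:\cM^0_k\to X$. We write
\[
M=\cM^0_k,\qquad M_r=\{|\pi|<r\}.
\]
The part of $M$ \emph{over} a subset of $X$ is its preimage under $\pi$.

\subsection{Approximate Solutions}

\begin{lem}\label{solve}
Let $A$ be a framed configuration whose curvature is bounded in $L^2$, and suppose that $\ve=\|F^+\|_{L^{6/5}}+\|F^+\|$ is small. There is a monopole $A+b$, depending smoothly and gauge-equivariantly on $A$, with $\|b\|_{H^1}\le C\ve$, and $b=0$ if $\ve=0$. Let $\Pi$ be the orthogonal projection onto $\ker\cD_{A+b}$. A variation $\dot A\in H^1$ induces the tangent vector
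\begin{equation}\label{deriv}
\Pi\dot A+O(\ve\|\dot A\|_{H^1}),\qquad\text{and}\qquad \|(1-\Pi)a\|\le C\|\cD_{A+b}\,a\|_{L^{6/5}}.
\end{equation}
If $F$ is bounded with all derivatives and $F^+=O(\ve)$ in $H^\infty$, then $b=O(\ve)$ in $H^\infty$.
\end{lem}

\begin{proof}
Write $\cD=\cD_A$. The Weitzenb\"ock formulae and the Sobolev inequality give
\[
\|\cD^*v\|^2\ge(1-C\|F^+\|_{L^{3/2}})\|\nabla v\|^2,\qquad
\|\nabla b\|^2\le\|\cD b\|^2+C\|F\|\,\|b\|^{1/2}\|\nabla b\|^{3/2}.
\]
Hence $\cD^*(\cD\cD^*)^{-1}$ is uniformly bounded from $L^{6/5}$ to $L^2$, and from $L^{6/5}\cap L^2$ to $H^1$. This gives the second estimate in \eqref{deriv}. Multiplication is bounded from $H^1\times H^1$ to $L^{6/5}\cap L^2$. So the contraction mapping theorem solves $F^+_{A+b}=0$, $\rd_A^*b=0$ with $b=\cD^*v$ and $\|\nabla v\|+\|b\|_{H^1}\le C\ve$. The last assertion is elliptic regularity.

Differentiating the equation and pairing with $\dot v$ gives $\|\nabla\dot v\|\le C\|\dot A\|_{H^1}$. Since $\Pi\cD^*_{A+b}=0$, we obtain
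\[
\|\Pi\dot b\|\le C\big(\|\dot A\|_{L^3}\|v\|_{L^6}+\|b\|_{L^3}\|\dot v\|_{L^6}\big)\le C\ve\|\dot A\|_{H^1}.
\]
The induced tangent vector is $\Pi(\dot A+\dot b)$, so this proves \eqref{deriv}.
\end{proof}

\section{Cluster Charts}\label{clusters}

For a partition $k=k_1+\dots+k_n$, put
\[
P=(\cN_{k_1}\times\dots\times\cN_{k_n})/(\RR^3\times\TT),
\]
with the quotient metric $g_P$. We normalize its points so that $\pi=\sum\pi(m_j)$ has barycentre $0$. The circle bundle $(\prod\cN_{k_j})/\RR^3\to P$ has a flat connection orthogonal to its fibres. Let $L_\ell$ be the associated line bundle of weight $\ell$. When $n=1$, forms on $M$ with values in $L_\ell$ are the same as forms on $\tM$ of electric charge $\ell$.

\begin{thm}\label{chart}
There is $K=K(k)$ with the following property. Let $R\ge K$, and let $y_1,\dots,y_n\in\RR^3$ satisfy $\sum k_jy_j=0$ and $|y_i-y_j|\ge KR$ for $i\ne j$. Let $P_R\subset P$ be the set where $\pi(m_j)\subset B(y_j,2R)$ for all $j$. There is an embedding $G:P_R\to M$ such that:
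\begin{enumerate}
\item[(i)] $G^*g=(1+O(R^{-1/2}))\,g_P$.
\item[(ii)] $\pi\circ G=\pi+O(1)$, and the image contains every $m$ for which $\pi(m)$ has $k_j$ points in each $B(y_j,R)$.
\item[(iii)] $G^*L_\ell\cong L_\ell$ as flat unitary bundles.
\item[(iv)] If $\sum k_jt_j=0$, the parallel form $\sum t_j\langle\iota_\mu F_j,\cdot\rangle$ on $P$ corresponds, up to $O(R^{-1/2}|t|)$, to the form $\sum t_j\langle\chi_j\iota_\mu F,\cdot\rangle$ on $M$. Here $\chi_j:\RR^3\to[0,1]$ is any function equal to $1$ within distance $cR$ of the $j$-th group of points of $\pi(m)$, and to $0$ within distance $cR$ of the others.
\end{enumerate}
\end{thm}

We call $G$ a \emph{chart of size $R$ about} $y=\sum k_j[y_j]\in X$. For $n=1$ it is the identity. The purpose of (iv) is that its second form does not refer to the chart.

\begin{lem}\label{pigeon}
For any $x\in X$ and $r\ge K$ there is a chart of size $R\in[20r,Cr]$ about a point $y$ with $\dist(x,y)\le R/20$.
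\end{lem}

\begin{proof}
Start with each point of $x$ as its own cluster, and with $R=20r$. Whenever two clusters have barycentres closer than $KR$, merge them and multiply $R$ by a large constant. This stops after at most $k-1$ steps. Take the $y_j$ to be the barycentres.
\end{proof}

\subsection{Gluing and Cutting}

\begin{proof}[Proof of Theorem~\ref{chart} \textup{(i)}, \textup{(ii)} and \textup{(iv)}]
Let $s$ be a large fixed multiple of $R$, and take $K$ so large that $|y_i-y_j|\ge30s$. Write $B_j(t)=B(y_j,ts)$ and $\Omega(t)=\RR^3\setminus\bigcup B_j(t)$. Let $W(t)\subset\cN_k$ be the set of monopoles with $k_j$ points of their position in each $B_j(t)$. Let $U(t)\subset\prod\cN_{k_j}$ be the set where $\pi(m_j)\subset B_j(t)$ for all $j$. Let $\chi_j$ be a cut-off equal to $1$ on $B_j(3)$ and supported in $B_j(4)$. All cut-offs vary on the scale $s$.

\smallskip\noindent\emph{Step 1: abelian tails.}
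Let $A^0$ be the superposition of Dirac monopoles with Higgs field $(1-\sum k_j|x-y_j|^{-1})\bh$, where $\bh$ is a parallel unit section. For $A\in W(2)$, choose a gauge on $\Omega(3)$, compatible with the framing, in which $\Phi$ is a positive multiple of $\bh$. Then
\[
A=A^0+\alpha\bh+w,
\]
where $\alpha\in H^1$ is real and $w\perp\bh$. By \eqref{taubes}, $w$ and $\rd^+\alpha$ are $O(e^{-c\delta})$. The remaining gauge freedom is to add to $\alpha$ the differential of a function vanishing at infinity.

Let $\zeta$ be a cut-off equal to $0$ on each $B_j(4)$ and to $1$ on $\Omega(5)$. Applying $\cD_0^{-1}$ to $\cD_0(\zeta\alpha)$ gives $\zeta\alpha=\rd f+\sum\alpha_j'+\alpha^\flat$, where
\[
\alpha_j'=\sqrt2\,\cD_0^{-1}\big(0,(\rd\zeta\wedge\alpha)^+|_{B_j(5)}\big),\qquad
\alpha^\flat=\sqrt2\,\cD_0^{-1}(0,\zeta\,\rd^+\alpha).
\]
Outside $B_j(5)$, remove the component of $\alpha'_j$ which is radial about $y_j$, by subtracting the differential of a function vanishing at infinity. Call the result $\alpha_j$, the $j$-th \emph{tail}. It satisfies $\rd^+\alpha_j=0$. It depends linearly on the restriction of $\alpha$ to the shell $B_j(5)\setminus B_j(4)$, and outside $B_j(6)$
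\begin{equation}\label{tail}
|\nabla^i\alpha_j|\le C_i\,s^{1/2}|x-y_j|^{-2-i}\,\|\alpha\|_{L^2(\text{shell})}.
\end{equation}

The tail vanishes if that restriction extends to a form $\beta$ on $B_j(5)$ with $\rd^+\beta=0$. Indeed, in that case $(\rd\zeta\wedge\alpha)^+=-\rd^+((1-\zeta)\beta)$, so $\alpha'_j$ is exact outside $B_j(5)$. In particular the tails are gauge invariant. By \eqref{taubes} there is a gauge with $|\alpha|\le C/s$ on the shell, so $|\alpha_j|\le Cs|x-y_j|^{-2}$.

There is a unique gauge on $\Omega(6)$ in which $\alpha=\sum\alpha_j+\alpha^\flat$. In this gauge, cut off $\alpha^\flat$ and $w$ between the radii $7s$ and $8s$. We obtain a configuration $\widehat A$ with
\[
\widehat A=A^0+\textstyle\sum\alpha_j\bh\ \text{ on }\Omega(8),\qquad \widehat A-A=O(e^{-cs})\ \text{ in }H^\infty .
\]

Now vary $A$ by a unit tangent vector $a$. By Lemma~\ref{modes}, $a$ is $O(s^{-1/2})$ in $H^1(\Omega(3))$. An exponentially small gauge transformation keeps $\Phi$ parallel to $\bh$. By \eqref{tail}, $\dot\alpha_j=O(|x-y_j|^{-2})$. So the infinitesimal transformation $f\bh$ which preserves our gauge has $\rd f=O(s^{-1/2})$ in $H^1(\Omega(6))$. By Hardy's inequality and a scale-invariant extension operator, $f$ extends with the same bound to a function supported in $\Omega(5)$. Hence the variation of $\widehat A$ is
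\begin{equation}\label{var}
\textstyle\sum\chi_ja+O(s^{-1/2})\quad\text{in }H^1 .
\end{equation}
The same construction, with a single ball, applies to each factor of $U(2)$.

\smallskip\noindent\emph{Step 2: the two maps.}
For $i\ne j$, fix a trivialization of the $i$-th Dirac monopole over $B_j(10)$. Choose it so that the connection form $\alpha^0_i$, whose $\rd x_0$ component is $-k_i|x-y_i|^{-1}$, has $p$-th derivatives $O(s^{-1-p})$. Given tails $\alpha_i$, put
\[
\beta_j=\sum_{i\ne j}(\alpha_i^0+\alpha_i)\quad\text{on }B_j(10).
\]
Then $\rd^+\beta_j=0$, $\beta_j=O(s^{-1})$ and $\dot\beta_j=O(s^{-2})$.

To \emph{glue} $(A_j)\in U(2)$, take $\widehat A_j+\beta_j\psi(\widehat\Phi_j)$ on $B_j(10)$, and $A^0+\sum\alpha_j\bh$ on $\Omega(8)$. To \emph{cut} $A\in W(2)$, take for each $j$ the configuration $\widehat A-\beta_j\psi(\widehat\Phi)$ on $B_j(10)$, and the $j$-th Dirac monopole plus $\alpha_j\bh$ outside $B_j(8)$. In both cases the two definitions agree on the overlap.

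Adding $\beta\psi(\Phi)$ to a configuration, with $\rd^+\beta=0$, changes $F^+$ by $(\nabla\psi(\Phi)\wedge\beta)^+$. So the glued and the cut configurations have $F^+=O(s^{-1})$ in $L^{6/5}\cap H^\infty$. Lemma~\ref{solve} now gives smooth $\TT$-equivariant maps
\[
G:U(2)\to\cN_k,\qquad H:W(2)\to\textstyle\prod\cN_{k_j}.
\]
They change the Higgs fields on the balls by $O(s^{-1})$ and create no zeros outside. So they move positions by $O(1)$.

\smallskip\noindent\emph{Step 3: derivatives.}
Let $(a_j)$ be a unit tangent vector to $U(2)$. By \eqref{var} and the bounds on $\beta_j$ and $\dot\beta_j$, the glued configuration varies by $\sum\chi_ja_j+O(s^{-1/2})$ in $H^1$. Apply the operator $\cD$ of the glued monopole to $\chi_ja_j$. Apart from exponentially small terms, the result consists of products
\[
\rd\chi_j\cdot a_j,\qquad \chi_j[\beta_j\psi(\widehat\Phi_j),a_j],\qquad \chi_j[b,a_j].
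\]
By Lemmas~\ref{modes} and~\ref{solve}, their $L^{6/5}$ norms are $O(s^{-1/2})$, $O(s^{-1})$ and $O(s^{-1})$. Thus \eqref{deriv} gives the first of the following formulae, and the second is proved in the same way:
\begin{equation}\label{dG}
\rd G(a_1,\dots,a_n)=\textstyle\sum\chi_ja_j+O(s^{-1/2}),\qquad \rd H(a)=(\chi_ja)_j+O(s^{-1/2}).
\end{equation}
By Lemma~\ref{modes}, both derivatives are within $O(s^{-1/2})$ of quaternion-linear isometries. Hence $G$ and $H$ are orientation-preserving local diffeomorphisms. The curvature of the glued monopole is $\sum\chi_jF_j+O(s^{-1/2})$ in $L^2$. So \eqref{dG} also gives the relation in (iv), and shows that $\rd G$ preserves the generators of translations up to $O(s^{-1/2})$.

\smallskip\noindent\emph{Step 4: the degree.}
Let $z$ be the glued configuration of $(A_j)\in U(3/2)$, and $z+b$ the glued monopole. In this paragraph, estimates are in $H^\infty$, and $b=O(s^{-1})$. Rotate the Higgs field of $z+b$ into that of $z$ on $\Omega(3)$ by the shortest rotation, cut off further inside. This is a change of size $O(s^{-1})$. On the $j$-th shell, the form $\alpha$ of $z$ is that of $A_j$ plus $\sum_{i\ne j}\alpha_i$, and this sum contributes nothing to the $j$-th tail. So by \eqref{tail} the tails of $z+b$ differ from those of the $A_j$ by $O(s^{-1})$. The function $f$ which puts $z+b$ into the gauge of Step~1 therefore has $\rd f=O(s^{-1})$, and we extend it as before. Thus $\widehat{z+b}$ has a representative within $O(s^{-1})$ of $z$. After cutting, we obtain a representative of $HG(A_1,\dots,A_n)$ within $O(s^{-1})$ of $(A_j)$.

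All these operations are continuous and commute with gauge transformations. Apply Lemma~\ref{solve} along the segment between the two representatives. This gives a homotopy from $HG$ to the inclusion of $U(3/2)$ which moves positions by $O(1)$. The same argument applies to $GH$ on $W(3/2)$.

Since $\pi$ is proper, $HG$ has degree one over $U(1.4)$, and $GH$ has degree one over $W(1.4)$. All preimages count positively. Hence $G$ is injective on $U(1.3)$, and every point of $W(1)$ has exactly one preimage under $G$.

\smallskip\noindent\emph{Step 5: translations.}
Let $p$ be the barycentre of $\sum\pi(m_j)$, and let $\tau$ denote translation. On $U(1/2)$ the maps $G_t=\tau_{tp}\,G\,\tau_{-tp}$, $0\le t\le1$, move positions by $O(1)$. So $G_1$ has degree one over $W(1/3)$, and it commutes with translations where defined. Since $\rd p$ is bounded, the conclusions of Step~3 hold for $G_1$ as well. So every point of $W(1/3)$ has exactly one preimage under $G_1$.

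If $G_1$ takes two points with $p=0$ to translates of each other, the translation is $O(1)$. It follows that $G_1$ induces an embedding of the part of $P$ represented in $U(1/4)$ into $M$. This embedding has properties (i), (ii) and (iv).
\end{proof}

\subsection{Consequences}

\begin{lem}\label{push}
There is $\lambda>1$ such that for all large $r$ there is an isotopy $h_t$ of $M$, $0\le t\le1$, with $h_0=\mathrm{id}$ and $h_1(M_{\lambda r})\subset M_r$. Each $h_t$ is $C$-bi-Lipschitz, the speed is at most $Cr$, and $|\pi\circ h_t|\le|\pi|+C$. In particular, $\rho$ is comparable with $1+|\pi|$.
\end{lem}

\begin{proof}
Let $y=\sum k_j[y_j]$ be a unit vector in $X$, with distinct $y_j$, and take a chart of size $c_yr$ about $ry$. On $P$, take the parallel vector field which translates each $m_j$ with velocity $-ry_j$. Multiply it by $f(\pi/r)$, where $f\ge0$ is a Lipschitz cut-off near $y$. The result has size $O(r)$ and Lipschitz constant $O(1)$. Its flow covers a flow on $X/r$ which is independent of $r$. If the support of $f$ is small, that flow strictly decreases $|x|$ wherever $f>0$.

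Finitely many of the sets $\{f>0\}$ cover the unit sphere. The composite of the corresponding flows on $X$ maps the closed unit ball into the open one. So it maps the ball of radius $\lambda$ into that of radius $1/\lambda$, for some $\lambda>1$. Transfer the flows to $M$ using (i) and (ii), and perform them in turn. Iterating from the scale $r$ downwards gives $\rho\le Cr$ on $M_r$, and the opposite bound holds because $\pi$ is Lipschitz.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{chart} \textup{(iii)}]
Since $\cM_k=(\TT\times\tM)/\ZZ_k$, the flat connection on $\cM_k$ is $\rd\vartheta/k$ for a function $\vartheta:\cM_k\to\RR/2\pi\ZZ$. On the product, the connection is $\sum\rd\vartheta_j/k$. The circle-valued function $\vartheta\circ G_1-\sum\vartheta_j$ descends to the domain of the chart in $P$. Its gradient is $O(R^{-1/2})$, because $G_1$ is equivariant and nearly isometric. It suffices to show that it lifts to a real function on $P_R$.

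Take a loop in $P_R$. Move the barycentres of the clusters linearly to the $y_j$, and apply Lemma~\ref{push} repeatedly in each factor, keeping the barycentres fixed. If $s/R$ is large, this deformation stays in $U(1/4)$. It ends in a compact submanifold with boundary which, up to translating the factors, is independent of $R$ and $y$. The first homology of that submanifold is generated by finitely many loops. For large $R$ the function has winding number zero on each of them.
\end{proof}

\begin{lem}\label{bounded}
The manifold $M$ has bounded geometry, and the volume over a unit ball of $X$ is uniformly bounded.
\end{lem}

\begin{proof}
Apply Lemma~\ref{pigeon} with a large fixed $r$. The resulting charts are nearly isometric to subsets of finitely many compact sets, up to translation of the factors. This gives the volume bound. It also shows that all balls of some fixed radius have almost euclidean volume. Since $M$ is Ricci-flat, Anderson's regularity theorem \cite[Theorem~3.2]{An} gives bounded geometry.
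\end{proof}

\section{The Spectral Gap and the Coprime Case}\label{coprime}

From now on, forms take values in $L_\ell$. We write $k=qk'$, $\ell=q\ell'$, $D=\rd+\rd^*$, and
\[
\|u\|_R=\|u\|+R\|Du\|.
\]
Recall that $\|Du\|^2$ is the sum of the corresponding quantities for the components of $u$ of each degree.

Let $Z\subset X$ be the set of divisors $k'([z_1]+\dots+[z_q])$. It is isometric to $E/\Sigma_q$, where $E$ has the metric $k'\sum|\rd z_j|^2$. Let $S\subset Z$ be the subset where two of the $z_j$ coincide.

\subsection{Forms in a Chart}

Decompose the forms on $P$ according to the weights $(\ell_1,\dots,\ell_n)$ of the torus $\TT^n$, where $\sum\ell_j=\ell$. Each summand is the tensor product of the spaces of forms on the $\cM^0_{k_j}$ with values in $L_{\ell_j}$, and the space of forms on $\RR^{4(n-1)}$ which are constant in the $n-1$ relative phases. On this summand
\begin{equation}\label{split}
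D^2=\Delta_{\RR^{3(n-1)}}+\sum_j\Delta_{\cM^0_{k_j}}+\sum_j\frac{(\ell_j-k_j\ell/k)^2}{k_j}.
\end{equation}
The last term is at least $k^{-3}$ unless $(k_j,\ell_j)=q_j(k',\ell')$ for integers $q_j$. We call this exceptional summand, when it exists, the \emph{massless} one. On it, $D$ is the graded sum of the operators on the factors.

The following lemma lets us pass between $M$ and $P$, although we have compared the metrics only in $C^0$.

\begin{lem}\label{transplant}
Let $g$ and $g'=(1+O(\ve))g$ be complete metrics on a manifold, with $\ve$ small. For each $u\in\dom D_g$ there is $u'\in\dom D_{g'}$, of the same degree, with
\[
\|u'-u\|\le C\ve\|u\|,\qquad \|D_{g'}u'-D_gu\|\le C\ve\|D_gu\|.
\]
\end{lem}

\begin{proof}
Write $\langle\cdot,\cdot\rangle'=\langle B\,\cdot,\cdot\rangle$, so that $B=1+O(\ve)$. Let $Q$ be the $g'$-orthogonal projection onto $\ker\rd$. Put
\[
u'=u+Q(B^{-1}u-u)=B^{-1}u+(1-Q)(u-B^{-1}u).
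\]
The first expression gives $\rd u'=\rd u$. The second gives $\rd^{*}_{g'}u'=B^{-1}\rd^*_gu$.
\end{proof}

We apply this on $P$, after extending $G^*g$ from a slightly smaller chart by interpolation with $g_P$. We refer to this as \emph{transplanting}. To localize, we use functions $f_\alpha$ on $X$, supported in balls of radius $r$, with $\sum f_\alpha^2=1$ and
\begin{equation}\label{IMS}
\sum\|D(f_\alpha(\pi)u)\|^2\le C\|Du\|^2+Cr^{-2}\|u\|^2.
\end{equation}

\begin{lem}\label{gap}
There is $r_0$ such that, with $\cT=\{\dist(\pi,Z)\le r_0\}$,
\begin{equation}\label{gap1}
\|u\|\le C\|Du\|+C\|u\|_{L^2(\cT)}\qquad(u\in\dom D).
\end{equation}
If $u$ is harmonic of polynomial growth and $Y\subset X$ is bounded, then
\begin{equation}\label{agmon}
\|e^{-c\dist(\pi,Y)}u\|\le C\|e^{-c\dist(\pi,Y)}u\|_{L^2(\cT)}.
\end{equation}
\end{lem}

\begin{proof}
Fix a large $r$. A ball of radius $r$ far from $Z$ lies in a chart from Lemma~\ref{pigeon} with $y\notin Z$. Such a chart has no massless summand. For that ball, \eqref{split} and Lemma~\ref{transplant} give $\|f_\alpha u\|\le C\|D(f_\alpha u)\|$, with $C$ independent of $r$. Sum over $\alpha$ and absorb the last term of \eqref{IMS}. This proves \eqref{gap1}.

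If $\Delta u=0$, integration by parts gives $\|D(fu)\|=\big\||\rd f|\,u\big\|$. Apply \eqref{gap1} with $f=e^{-c\dist(\pi,Y)}$ and $c$ small. The integration is justified because $M$ has polynomial volume growth, by Lemma~\ref{bounded}.
\end{proof}

Applying \eqref{gap1} to a cut-off of $u$ gives, for large $r$,
\begin{equation}\label{offZ}
\|u\|_{L^2(\dist(\pi,Z)\ge r)}\le Cr^{-1}\|u\|_r .
\end{equation}

\subsection{Cohomology and Primitives}

We use the theorem of Segal and Selby \cite{SS} (see also \cite{FW}):
\begin{equation}\label{SS}
H^i(M;L_\ell)=\CC\ \text{ if } i=2(k-q),\qquad H^i(M;L_\ell)=0\ \text{ otherwise}.
\end{equation}
They also prove that for $q=1$ the non-zero classes have compactly supported representatives.

The next lemma is Gromov's argument \cite{Gr}, as applied to monopoles by Hitchin.

\begin{lem}\label{gromov}
If $u\in\dom D$ has degree $i\ne2k-2$ and is supported in $M_r$, with $r\ge1$, then $\|u\|\le Cr\|Du\|$. In particular, $\cH^i_{k,\ell}=0$.
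\end{lem}

\begin{proof}
By \cite[\S4.2]{Hi}, a K\"ahler form $\omega$ on $M$ is $\rd\theta$ with $|\theta|\le C\rho$. By Hodge duality we may assume that $i<2k-2$. Then
\[
\|u\|^2\le\|\omega\wedge u\|^2=\langle\theta\wedge u,\rd^*(\omega\wedge u)\rangle+\langle\theta\wedge\rd u,\omega\wedge u\rangle\le Cr\|u\|\|Du\|,
\]
since $\omega\wedge$ commutes with $\Delta$. For the last statement, apply this to cut-offs of a harmonic form and let $r\to\infty$.
\end{proof}

Let $\beta$ be a smooth form on $M$ with $\rd\beta\in L^2$. Define
\[
\nu_\beta(r)=\inf_\xi\|\beta-\rd\xi\|_{L^2(M_r)},
\]
where $\xi$ and $\rd\xi$ are locally in $L^2$ on $M$. The minimizing sequences converge to a form $\beta_r$ on $M_r$, with $\rd\beta_r=\rd\beta$ and $\rd^*\beta_r=0$.

\begin{lem}\label{double}
For each $t>1$ and all large $r$, we have $\nu_\beta(tr)\le C_t(\nu_\beta(r)+r\|\rd\beta\|)$. If $u=\rd\beta$ is an $L^2$ harmonic form, then
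\begin{equation}\label{stokes}
\|u\|^2_{L^2(M_{r/2})}\le C\,\frac{\nu_\beta(r)}{r}\,\|u\|_{L^2(M\setminus M_{r/2})}.
\end{equation}
\end{lem}

\begin{proof}
Let $\beta'=\beta-\rd\xi$, and let $I$ be the homotopy operator of the isotopy in Lemma~\ref{push}. Then $\beta'+\rd I\beta'=h_1^*\beta'-I\rd\beta$. The norm of the right side on $M_{\lambda r}$ is at most $C\|\beta'\|_{L^2(M_r)}+Cr\|\rd\beta\|$. Iteration gives the first claim. For the second, write $\langle u,fu\rangle=\langle\beta',\rd^*(fu)\rangle$, where $f$ is a cut-off equal to $1$ on $M_{r/2}$ and supported in $M_r$.
\end{proof}

\begin{prop}\label{q=1}
Let $q=1$. Then $0$ is an isolated point of the spectrum of $D$. The harmonic forms of polynomial growth are the multiples of a single form $\sigma$, which has degree $2k-2$ and decays exponentially.
\end{prop}

\begin{proof}
Here $Z=\{0\}$, so $\cT$ is compact. By \eqref{gap1}, $D$ is Fredholm. By \eqref{agmon} with $Y$ a point, and Lemma~\ref{bounded}, harmonic forms of polynomial growth decay exponentially. They have degree $2k-2$ by Lemma~\ref{gromov}.

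If such a form is $\rd\beta$, then $\nu_\beta$ grows at most polynomially by Lemma~\ref{double}, and \eqref{stokes} shows that the form is zero. So $\ker D$ injects into $H^{2k-2}(M;L_\ell)=\CC$. The harmonic projection of a compactly supported representative of a non-zero class is non-zero.
\end{proof}

\section{The Flat Model}\label{flat}

For the rest of the paper $q>1$, and we put $N=\dim E=3(q-1)\ge3$. Our first aim is to show that low-energy forms do not concentrate near the collisions.

\begin{thm}\label{nonconc}
For $1\le r\le R$ and $u\in\dom D$,
\begin{equation}\label{H}
\|u\|_{L^2(\dist(\pi,S)\le r)}\le C(r/R)^\gamma\|u\|_R .
\end{equation}
Moreover, $\cH^i_{k,\ell}=0$ for all $i$.
\end{thm}

The proof is by induction on $k$ and occupies this section. We assume the theorem for all smaller charges.

\begin{lem}\label{away}
For $1\le r\le t$, the norm of $u$ on the set where $\dist(\pi,S)\le r$ and $|\pi|\ge t$ is at most $C(r/t)^\gamma\|u\|_t$.
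\end{lem}

\begin{proof}
We may assume that $t/r$ is large. By \eqref{IMS} and Lemma~\ref{pigeon}, we may also assume that $u$ is supported in a chart of size at least $ct$ with $n\ge2$. Transplanting costs $O(t^{-1/2})\|u\|_t$. By \eqref{split}, all summands but the massless one contribute $O(t^{-1})\|u\|_t$. Suppose the massless summand exists. In the chart, $\dist(\pi,S)\le r+C$ implies that, for some $j$ with $q_j>1$, the position of $m_j$ is within $Cr$ of the collision set for $\cM^0_{k_j}$. Apply \eqref{H} in that factor.
\end{proof}

\subsection{Comparison with the Flat Operator}

Consider the $\Sigma_q$-invariant forms on $\RR^4\otimes V=V\oplus E$ which are constant along $V$, and raise their degrees by $2(k-q)$. We call these \emph{flat forms}. They are invariant functions on $E$ with values in $\Lambda^*(\RR^4\otimes V)\otimes\CC$, and we take their $L^2$ norms over $Z=E/\Sigma_q$. On them we have $\rd$ and the constant-coefficient operator $D_0=\rd+\rd^*$, whose square is the Laplacian of $E$.

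At scale $R$ we compare $RD$ with $D_0$. In doing so, a function $f$ on $X$ acts on forms on $M$ as $f(\pi/R)$, and on flat forms by restriction to $Z$. Supports are compared in the same way. Put
\[
e(u)=R^{-\gamma}\|u\|_R+\|u\|_{L^2(\dist(\pi,S)\le R^{1-\gamma})}.
\]

\begin{prop}\label{J}
There is $\gamma>0$ such that for all $x\in Z$ and all large $R$ there is a degree-preserving linear map $J$, from flat $L^2$ forms to $L^2$ forms on $M$, with the following properties. It has norm at most $C$ and moves supports by at most $R^{-\gamma}$. If $u\in\dom D$ and the smooth flat form $\varphi$ are supported in the unit ball about $x/R$, then
\begin{enumerate}
\item[(a)] $\|u-JJ^*u\|\le Ce(u)$;
\item[(b)] $\|D_0J^*u-J^*(RDu)\|_{H^{-1}}\le Ce(u)$;
\item[(c)] $\|J^*J\varphi-\varphi\|+\|R\,\rd J\varphi-J\rd\varphi\|\le CR^{-\gamma}\|\varphi\|_{C^2}$.
\end{enumerate}
\end{prop}

By changing $R$, we may use a ball of any fixed radius. The support property gives $\|fJ-Jf\|\le CR^{-\gamma}\operatorname{Lip}f$.

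\begin{proof}
By Lemma~\ref{pigeon}, after moving $x$ and enlarging $R$ by a bounded factor, we may assume that $x\in Z$ is the centre of a chart of size $10R$.

\smallskip\noindent\emph{Step 1: a reference form.}
We claim that over $B(x,4R)$ there is a form $\Theta$ of degree $2(k-q)$ with
\[
\|\Theta\|=1,\qquad R\|D\Theta\|=O(R^{-1/2}),
\]
which has norm at least $c$ over the part of $B(x,R)$ at distance at least $cR$ from $S$.

Suppose first that $x=0$. Let $\beta$ represent a non-zero class in \eqref{SS}. By Poincar\'e duality, $\nu_\beta(r)>0$ for large $r$. Take $\Theta=\beta_{4R}/\nu_\beta(4R)$, so that $D\Theta=0$. By Lemma~\ref{double}, $\Theta$ has norm at least $c$ on $M_{R/2}$. Its degree is not $2k-2$, so Lemma~\ref{gromov} applies to a cut-off of $\Theta$. It shows that $\Theta$ has norm at least $c$ on $M_R\setminus M_{R/2}$. Lemma~\ref{away} now gives the claim.

If $x\ne0$, the chart has $n\ge2$ and $k_j=q_jk'$. On the $j$-th factor take the form $\sigma$ of Proposition~\ref{q=1} if $q_j=1$. If $q_j>1$, take the minimal representative of the class \eqref{SS} on the set $|\pi|<10R$. The product of these forms is annihilated by $D$ on $P$, over $B(x,6R)$. It has the required lower bound, by Lemma~\ref{double} and \eqref{H} in the factors. Cut it off outside $B(x,5R)$, transplant it and normalize.

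\smallskip\noindent\emph{Step 2: local maps.}
Let $\eta=R^{-a}$, with $a>0$ small. We write $\approx$ for equality in $L^2$ up to $O(R^{-\gamma_0}\eta^{-C})$, where $\gamma_0>0$ and $C$ do not depend on $a$.

Cover the part of $Z\cap B(x/R,2)$ at distance at least $\eta$ from $S$ by $O(\eta^{-N})$ balls $U_\alpha$ of radius $c\eta$. We arrange that they have bounded overlap, and that the concentric balls of half the radius still cover. The diagonals in $E$ have codimension three. So, after adding some balls in $B(x/R,3)$ at distance at least $c'\eta$ from $S$, any two balls are joined by a chain whose successive overlaps have size comparable with $\eta$.

A fixed enlargement of each $U_\alpha$ lies in a chart $G_\alpha$ of size comparable with $\eta R$, with $q$ clusters of charge $k'$. The centres of the clusters give coordinates $z\in E$ on $P$. Let $\sigma$ be the form of Proposition~\ref{q=1} for $(k',\ell')$. For $\varphi\in L^2(U_\alpha)$, let $J_\alpha\varphi$ be the image under $G_\alpha$ of
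\begin{equation}\label{ansatz}
\varphi(z/R)\wedge\sigma\wedge\dots\wedge\sigma .
\end{equation}
Here we normalize so that \eqref{ansatz} is an isometry, and we cut off each $\sigma$ where its cluster has diameter about $\sqrt R$. This cut-off has an exponentially small effect, and on its support $\pi/R=z/R+O(R^{-1/2})$. So, up to $\approx$, the map $J_\alpha$ is isometric and commutes with Lipschitz functions. It also intertwines $\rd$ with $R\,\rd$ on compactly supported forms.

On $P$, the forms \eqref{ansatz} make up a subspace invariant under $D$. By \eqref{split} and Proposition~\ref{q=1}, $|D|\ge c$ on its orthogonal complement. Let $\|u\|_R\le1$. Cut off $u$ to the chart, transplant it, and project onto this subspace. We obtain $\varphi_\alpha$, of the same degree as $u$, with
\begin{equation}\label{local}
\|\varphi_\alpha\|_{H^1}\le C\eta^{-1},\qquad u\approx J_\alpha\varphi_\alpha,\qquad J_\alpha^*(RDu)\approx D_0\varphi_\alpha\qquad\text{over }U_\alpha .
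\end{equation}

\smallskip\noindent\emph{Step 3: phases.}
Apply \eqref{local} to $\Theta$. Then $\varphi_\alpha$ has the lowest possible degree, so it is a function, and its gradient is $\approx0$. By the Poincar\'e inequality, $\Theta\approx c_\alpha J_\alpha1$ over $U_\alpha$ for a constant $c_\alpha$. Comparing norms on overlaps, and following chains, gives $|c_\alpha|\approx|c_\beta|$ for all $\alpha,\beta$. By Step~1 and \eqref{offZ}, this common value is bounded below. Multiply each $J_\alpha$ by the phase of $c_\alpha$. Then $J_\alpha1\approx J_\beta1$ over overlaps.

Now $J_\alpha\varphi$ is obtained from $J_\alpha1$ by multiplying by the coefficients of $\varphi$, and wedging with parallel $1$-forms on $P$. By parts (ii) and (iv) of Theorem~\ref{chart}, these operations are independent of $\alpha$ up to $\approx$, when $\varphi$ is Lipschitz. So on overlaps
\begin{equation}\label{overlap}
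J_\alpha\varphi\approx J_\beta\varphi
\end{equation}
if $\varphi$ has Lipschitz norm $O(\eta^{-C})$. The same holds if $\varphi$ only has $H^1$ norm $O(\eta^{-C})$: mollify at a scale equal to a small negative power of $R$, and decrease $\gamma_0$. In particular, $\varphi_\alpha\approx\varphi_\beta$ on overlaps in \eqref{local}.

\smallskip\noindent\emph{Step 4: patching.}
Choose smooth cut-offs $\chi_\alpha\ge0$ on the scale $\eta$, supported in the $U_\alpha$. We arrange that $\chi=\sum\chi_\alpha$ equals $1$ on $Z\cap B(x/R,3/2)$, except within distance $C\eta$ of $S$. Put $J=\sum J_\alpha\chi_\alpha$. It is bounded and moves supports by $O(\eta)$. If $\|u\|_R\le1$, then
\[
J^*u\approx\sum\chi_\alpha\varphi_\alpha,\qquad JJ^*u\approx\sum J_\alpha(\chi\chi_\alpha\varphi_\alpha).
\]
Extend the $\chi_\alpha$ to Lipschitz functions on $X$, supported near the $U_\alpha$. By \eqref{local}, the last sum is $\approx\chi^2u$. By \eqref{offZ} with $r=\sqrt R$, the difference $u-\chi^2u$ is $\approx0$ except within distance $C\eta$ of $S$. This gives (a).

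Next, on each $U_\beta$,
\[
D_0\sum\chi_\alpha\varphi_\alpha\approx J^*(RDu)+\rd\chi\cdot\varphi_\beta,
\]
where the dot is Clifford multiplication. The last term is $\approx0$ except within distance $C\eta$ of $S$, and there $|\rd\chi|\le C/\dist(\cdot,S)$. Since $S$ has codimension three, Hardy's inequality bounds the $H^{-1}$ norm of this term by the norm of $u$ near $S$. This gives (b).

Finally, \eqref{overlap} gives $J^*J\varphi\approx\chi^2\varphi$. It also gives $R\,\rd J\varphi-J\rd\varphi\approx J_\beta(\rd\chi\wedge\varphi)$ over $U_\beta$. The $C\eta$-neighbourhood of $S$ in the ball has volume $O(\eta^3)$. So both errors in (c) are $O(\eta^{1/2})\|\varphi\|_{C^2}$, up to $\approx$.

Choose $a$ so small that all errors denoted by $\approx$ are $O(R^{-a})$, and take $\gamma=a/2$.
\end{proof}

\begin{lem}\label{compact}
Take $x=0$, and let $R\to\infty$ along a sequence. Suppose that the $u_R$ are supported in $M_{CR}$, that $\|u_R\|_R$ is bounded, and that $e(u_R)\to0$. Then along a subsequence $J^*u_R$ converges in $L^2$ to a flat form $\varphi\in H^1$, and
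\[
\|u_R-J\varphi\|\to0,\qquad J^*(RDu_R)\rightharpoonup D_0\varphi .
\]
The norm of $u_R$ over any rescaled ball or annulus about $0$ tends to the corresponding norm of $\varphi$.
\end{lem}

\begin{proof}
By (b) and ellipticity of $D_0$, the form $J^*u_R$ is the sum of a form bounded in $H^1$ and a form tending to zero in $L^2$. Apply Rellich's theorem, then (a) and (b). For the last statement, (a) and the commutator bound give $\langle fu_R,u_R\rangle\to\langle f\varphi,\varphi\rangle$ for Lipschitz $f$.
\end{proof}

\subsection{The Origin}

\begin{lem}\label{origin}
If $\cH^i_{k,\ell}=0$, then \eqref{H} holds for forms of degree $i$.
\end{lem}

\begin{proof}
Let $a_j$ be the norm of $u$ on the set $64^j\le|\pi|<64^{j+1}$. We claim that there is $j_0$ such that
\begin{equation}\label{annuli}
a_j\le\tfrac14(a_{j-1}+a_{j+1})+C\,64^j\|Du\|\qquad(j>j_0).
\end{equation}
A solution of $D_0\varphi=0$ on an annulus in $E$ is a sum of homogeneous solutions, mutually orthogonal on spheres. Their degrees $m$ satisfy $m\ge0$ or $m\le1-N$. The squared norm of such a term changes by the factor $64^{2m+N}$ from one annulus to the next, and $|2m+N|\ge1$. So for flat solutions $a_j\le\frac18(a_{j-1}+a_{j+1})$.

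If \eqref{annuli} failed, there would be a sequence of forms with $j\to\infty$, $a_j=1$, $a_{j-1}+a_{j+1}\le4$ and $64^j\|Du\|\to0$. By Lemma~\ref{away}, Lemma~\ref{compact} applies to their cut-offs inside the three annuli. The limit would violate the flat inequality. This proves \eqref{annuli}.

Now let $R=64^p$ and $\|u\|_R=1$. The discrete maximum principle, applied to \eqref{annuli}, gives
\begin{equation}\label{barrier}
a_j\le2^{j_0-j}a_{j_0}+C\,2^{j-p}\qquad(j_0\le j\le p).
\end{equation}
Let $b$ be the norm of $u$ on the set $|\pi|<64^{j_0+1}$. We claim that $b\le C2^{-p}$. Otherwise there is a sequence with $2^pb\to\infty$. Then $D(u/b)\to0$, and by \eqref{barrier} a subsequence of $u/b$ converges locally to a non-zero element of $\cH^i_{k,\ell}$. This is a contradiction.

Summing \eqref{barrier} now gives $\|u\|_{L^2(M_t)}\le C(t/R)^{1/6}\|u\|_R$ for $1\le t\le R$. Combine this with Lemma~\ref{away}, taking $t=\sqrt{rR}$.
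\end{proof}

\begin{proof}[Proof of Theorem~\ref{nonconc}]
By Lemmas~\ref{gromov} and~\ref{origin}, it remains to show that $\cH^{2k-2}_{k,\ell}=0$. Let $u$ be a non-zero element. By \eqref{SS}, $u=\rd\beta$. By \eqref{stokes}, $\nu_\beta(R)/R\to\infty$. So Lemma~\ref{double} gives $\nu_\beta(4R)\le C\nu_\beta(R)$.

The forms $v_R=\beta_{4R}/\nu_\beta(R)$ are therefore bounded in $L^2(M_{4R})$, and $R\|Dv_R\|\to0$ there. They have degree $2k-3$, in which \eqref{H} is already known. Apply Lemma~\ref{compact} to cut-offs of the $v_R$. The limit $\varphi$ satisfies $D_0\varphi=0$ on $B(0,2)$, so it is smooth and closed there.

The cohomology of the flat forms on a ball is $(\Lambda^*V\otimes\CC)^{\Sigma_q}=\CC$, in the even degree $2(k-q)$. So $\varphi=\rd\xi$ on $B(0,3/2)$, for a smooth flat form $\xi$ supported in $B(0,2)$. By Proposition~\ref{J}(c),
\[
\|v_R-R\,\rd J\xi\|_{L^2(M_R)}\to0 .
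\]
But this norm is at least $1$, by the definition of $\nu_\beta(R)$. This contradiction completes the induction.
\end{proof}

From now on, after decreasing $\gamma$, we have $e(u)\le CR^{-\gamma}\|u\|_R$ for all $u$.

\section{Proof of the Main Theorem}\label{proof}

The case $q=1$ is Proposition~\ref{q=1}, so we continue to assume that $q>1$. Put
\[
\fm(r)=r^{-N}\|u\|^2_{L^2(M_r)},
\]
and let $\fm_0(r)$ be the corresponding quantity for a flat form. For a flat harmonic form, $\fm_0(r)=\sum_{m\ge0}c_mr^{2m}$ with $c_m\ge0$, the terms coming from its homogeneous components.

\begin{lem}\label{approx}
Let $x\in Z$, and let $u$ be harmonic over $B(x,R)$, with norm $1$ there. There is a flat harmonic form $\varphi$ on $B(x/R,1/4)$ such that
\[
\Big|\int_M f(\pi/R)|u|^2-\int_Z f|\varphi|^2\Big|\le CR^{-\gamma}\operatorname{Lip}f
\]
for all Lipschitz $f$ supported in $B(x/R,1/8)$.
\end{lem}

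\begin{proof}
Let $v=RDu$, so that $Dv=0$. Let $\chi$ be a cut-off equal to $1$ on the ball of radius $1/2$, and supported in that of radius $3/4$. Caccioppoli's inequality bounds $\|\chi u\|_R$ and $\|\chi v\|_R$. Apply Proposition~\ref{J}(b) to both forms. On the ball of radius $1/3$, this gives $D_0^2J^*(\chi u)=O(R^{-\gamma})$ in $H^{-2}$. So on the ball of radius $1/4$, $J^*(\chi u)$ is within $O(R^{-\gamma})$ of a harmonic form in $L^2$. Now use (a) and the commutator bound.
\end{proof}

The same use of (b) shows that limits of harmonic forms in Lemma~\ref{compact} are harmonic.

\subsection{Pointwise and Mean Growth}

\begin{prop}\label{mean}
Let $u$ be harmonic on $M$, and let $\mu\ge0$. Then $|u|=O(\rho^\mu)$ if and only if $\fm(r)=O(r^{2\mu})$. If $u$ tends to zero at infinity, then $u=0$.
\end{prop}

\begin{proof}
By Lemma~\ref{bounded}, each of these conditions implies polynomial growth, so \eqref{agmon} is available. Also, $\cT\cap M_r$ has volume $O(r^N)$. Take $Y=B(0,r)$ in \eqref{agmon}. We see that $|u|=O(\rho^\mu)$ implies $\fm(r)=O(r^{2\mu})$, and that $u\to0$ implies $\fm(r)\to0$.

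For the converse, let $z\in E$ have image $x\in Z$. Fix a radial Lipschitz function $f\ge0$ on $E$, equal to $1$ on the unit ball and supported in the ball of radius $2$. Extend the function $\sum_{\tau\in\Sigma_q}f((\cdot-\tau z)/r)$ from $Z$ to a function $F_r\ge0$ on $X$, with Lipschitz constant $C/r$ and support in $B(x,Cr)$. Then $F_r\ge1/2$ on $B(x,cr)$. Put
\[
I(r)=r^{-N}\int_MF_r(\pi)|u|^2 .
\]
For a flat harmonic form, the corresponding quantity is $r^{-N}\int_Ef((\cdot-z)/r)|\varphi|^2$. This is non-decreasing in $r$, since $|\varphi|^2$ is subharmonic. Hence Lemma~\ref{approx} gives
\[
I(r/2)\le I(r)+Cr^{-\gamma}I(C_1r)
\]
for large $r$, where $C_1$ is a fixed power of $2$. The product of the factors $1+Cr^{-\gamma}$ over dyadic $r$ converges. Iterating down from a dyadic scale $R\ge|x|$, we obtain, for a large fixed $r_1$,
\begin{equation}\label{mvi}
\int_{\pi\in B(x,r_1)}|u|^2\le C\,\fm(CR).
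\end{equation}
The sets in \eqref{mvi} cover $\cT$. If $\fm(r)=O(r^{2\mu})$, then \eqref{mvi}, \eqref{agmon} with $Y$ a point, and local elliptic estimates give $|u|=O(\rho^\mu)$. If $\fm(r)\to0$, then letting $R\to\infty$ in \eqref{mvi} gives $u=0$ on $\cT$. Then $u=0$ by \eqref{agmon}.
\end{proof}

\subsection{The Dimension Count}

Fix the degree $i$. Let $\mathcal F_\mu$ be the space on the right of \eqref{formula}. It is the space of flat harmonic polynomial $i$-forms of polynomial degree at most $\mu$.

\begin{lem}\label{circles}
Let $\mu>0$ be a non-integer. There is $r_\mu$ such that, if $r\ge r_\mu$ and $u$ is harmonic on $M_{2r}$, then
\[
\fm(2r)\le4^\mu\fm(r)\quad\Longrightarrow\quad\fm(r)\le4^\mu\fm(r/2).
\]
\end{lem}

\begin{proof}
Otherwise Lemma~\ref{compact} produces a flat harmonic form on $B(0,2)$ with
\[
\fm_0(1)=1,\qquad \fm_0(2)\le4^\mu,\qquad \fm_0(1/2)\le4^{-\mu}.
\]
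Then equality holds in the Cauchy--Schwarz inequality $\fm_0(1)^2\le\fm_0(2)\fm_0(1/2)$. So the form is homogeneous of degree $\mu$, which is impossible.
\end{proof}

\begin{prop}\label{count}
If $\mu>0$ is not an integer, then $\dim\cH^i_{k,\ell}(\mu)=\dim\mathcal F_\mu$.
\end{prop}

\begin{proof}
We use Proposition~\ref{mean} throughout.

For the upper bound, choose $\mu'>\mu$ with the same integer part. Every $u\in\cH^i_{k,\ell}(\mu)$ satisfies $\fm(r)\le4^{\mu'}\fm(r/2)$ for all $r\ge r_{\mu'}$. Indeed, by Lemma~\ref{circles} a failure at $r$ would persist at all $2^jr$, and this is incompatible with the growth of $u$.

Take a finite-dimensional subspace of $\cH^i_{k,\ell}(\mu)$. Choose bases of it which are orthonormal on $M_R$, and let $R\to\infty$. These bases are bounded on $M_{2R}$. So Lemma~\ref{compact} gives a space of flat harmonic forms of the same dimension, all of which satisfy $\fm_0(1)\le4^{\mu'}\fm_0(1/2)$. None of its non-zero elements can have only components of degree greater than $\mu'$. So it injects into $\mathcal F_\mu$.

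For the lower bound, note first that $\|v\|\le CR\|Dv\|$ for $v$ supported in $M_{8R}$, when $R$ is large. Otherwise Lemma~\ref{compact} would give a non-zero compactly supported solution of $D_0\varphi=0$.

Let $\chi$ be a radial cut-off equal to $1$ on $B(0,4)$ and supported in $B(0,7)$. Given $\varphi\in\mathcal F_\mu$, we may therefore solve the Dirichlet problem
\[
R^2\Delta u_R=JD_0^2(\chi\varphi)\quad\text{on }M_{8R},
\]
with $\|u_R\|_R$ bounded. The solution is harmonic on $M_{3R}$. Any limit $\varphi'$ given by Lemma~\ref{compact} lies in $H^1_0(B(0,8))$. Apply Proposition~\ref{J}(b) to cut-offs of $RDu_R$, and use (c). This gives $D_0^2\varphi'=D_0^2(\chi\varphi)$ in $B(0,8)$, so $\varphi'=\chi\varphi$.

On $\mathcal F_\mu$ we have $\fm_0(2)\le4^{\lfloor\mu\rfloor}\fm_0(1)$, and $\lfloor\mu\rfloor<\mu$. So for large $R$ the restrictions of the $u_R$ to $M_{2R}$ form a space of dimension $\dim\mathcal F_\mu$, on which $\fm(2R)\le4^\mu\fm(R)$. Take $R=2^pr_\mu$. Lemma~\ref{circles} then gives
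\[
\fm(2^jr_\mu)\le4^{\mu j}\fm(r_\mu)\qquad(0\le j\le p).
\]
Choose bases which are orthonormal on $M_{r_\mu}$, and let $p\to\infty$. By elliptic estimates, a subsequence converges to $\dim\mathcal F_\mu$ independent harmonic forms on $M$ with $\fm(r)=O(r^{2\mu})$.
\end{proof}

\subsection{Integer Exponents}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $m\ge0$ be an integer. By Proposition~\ref{count}, the space $\cH^i_{k,\ell}(\mu)$ is the same for all $\mu\in(m,m+1)$. It remains to show that each of its elements $u$ has $\fm(r)=O(r^{2m})$.

Fix a radial Lipschitz function $f\ge0$ on $X$, equal to $1$ on the unit ball and compactly supported. Put
\[
n_j=2^{-jN}\int_Mf(2^{-j}\pi)|u|^2,\qquad \lambda=4^m .
\]
We know that $n_j=O(t^j)$ for every $t>\lambda$. Fix $t\in(\lambda,4\lambda)$ with $t'=2^{-\gamma}t<\lambda$.

For a flat harmonic form, the corresponding sequence is a non-negative combination of the sequences $(4^{pj})_j$, for integers $p\ge0$. For each such $p$ we have $(4^p-\lambda)(4^p-4\lambda)\ge0$. So Lemma~\ref{approx}, applied at a fixed multiple of the scale $2^j$, gives
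\[
n_{j+1}-5\lambda n_j+4\lambda^2n_{j-1}\ge-Ct'^{\,j},
\]
where $C$ now depends on $u$. With $w_j=n_{j+1}-\lambda n_j$, this reads
\[
w_{j-1}\le(4\lambda)^{-1}(w_j+Ct'^{\,j}).
\]
Since $w_j=o((4\lambda)^j)$, iteration gives $w_j\le Ct'^{\,j}$. Therefore
\[
\lambda^{-j-1}n_{j+1}\le\lambda^{-j}n_j+C(t'/\lambda)^j,
\]
and so $n_j=O(\lambda^j)$. By Proposition~\ref{mean}, $u\in\cH^i_{k,\ell}(m)$. This proves \eqref{formula} for all $\mu\ge0$. The statements about decay are contained in Propositions~\ref{q=1} and~\ref{mean}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Lp}]
By Lemma~\ref{bounded}, a harmonic form in $L^p$ with $p<\infty$ tends to zero at infinity. If $q>1$, it therefore vanishes. If $q=1$, every bounded harmonic form is a multiple of $\sigma$. This form lies in every $L^p$, since it decays exponentially and $M$ has polynomial volume growth. Finally, if $q>1$, then \eqref{formula} with $\mu=0$ gives a non-zero bounded harmonic form of degree $2(k-q)$.
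\end{proof}

\end{document}
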